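\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathscr{E}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\D}{\mathscr{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
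\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{\textsc{On the converse of Pansu's theorem for null sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\leftskip 1cm \rightskip 1cm \parindent 0pt \footnotesize
\textsc{Abstract.} Let $\GG$ be a Carnot group of rank $r$. We prove that for $m\ge r$ the sets of points where Lipschitz maps $\GG\to\R^m$ fail to be Pansu differentiable are exactly the $G_{\delta\sigma}$ sets of Haar measure zero. The bound on $m$ is optimal in every Carnot group: for $m<r$ there is a null set that contains a point of differentiability of every Lipschitz map $\GG\to\R^m$.
\par\medskip
\textsc{Keywords:} Lipschitz maps, Carnot groups, Pansu's theorem, Zahorski's theorem, universal differentiability sets.
\par\medskip
\textsc{MSC (2020):} 26B05, 26A27, 28A75, 42B20, 53C17.
\par}

\section{Introduction}

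By Rademacher's theorem, the points where a Lipschitz map $f:\R^n\to\R^m$ is not differentiable form a Lebesgue null set. One can look for a converse in terms of measures or in terms of sets. De Philippis and Rindler \cite{DR}, building on Alberti and Marchese \cite{AM}, proved that the theorem fails for every singular measure. The question for sets is stronger: given a null set, is there a Lipschitz map that is differentiable at \emph{no} point of it? On the line the answer is positive, and Zahorski \cite{Za} showed that the non-differentiability sets are precisely the null $G_{\delta\sigma}$ sets, see also \cite{FP}. For $m<n$ the answer is negative, by Preiss \cite{Pr} for $m=1$ and by Preiss and Speight \cite{PrS} in general. For $m\ge n$ a positive answer was obtained in the plane by Alberti, Cs\"ornyei and Preiss \cite{ACP}. In higher dimension it follows from their work and a result announced by Cs\"ornyei and Jones (see \cite{PrS}), of which we know no published proof. The problem of finding an analogue of Zahorski's description for $n>1$ is discussed in \cite{MP}.

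In a Carnot group the role of Rademacher's theorem is played by Pansu's theorem \cite{Pa}. Its converse for measures is due to De Philippis, Marchese, Merlo, Pinamonti and Rindler \cite[Theorem 1.1]{DMMPR}: a Radon measure with respect to which all Lipschitz maps are Pansu differentiable almost everywhere is absolutely continuous with respect to the Haar measure. The PDE part of their argument was recently extended to general left-invariant operators in \cite{DGMV}. For sets, the results known to us in non-abelian groups are negative and concern real-valued functions. Null \emph{universal differentiability sets}, that is, null sets containing a point of differentiability of every Lipschitz function, exist in Heisenberg groups \cite{PS1}, in groups of step two \cite{LPS}, and in groups with sufficiently many deformable directions \cite{PS2}. Pinamonti and Speight \cite{PS2} showed that the method of these papers breaks down in the free group of rank two and step three, and asked whether that group contains such a set.

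We settle the question for sets in all Carnot groups and for all Euclidean targets. The \emph{rank} of a Carnot group is the dimension of its horizontal layer, and \emph{null} always refers to the Haar measure.

\begin{theorem}\label{t:main}
Let $\GG$ be a Carnot group of rank $r$, let $m\ge r$ and let $E\subset\GG$. The following are equivalent:
\begin{itemize}
\item[(i)] $E$ is a null set of class $G_{\delta\sigma}$;
\item[(ii)] there is a Lipschitz map $f:\GG\to\R^m$ that is Pansu differentiable at every point of $\GG\setminus E$ and at no point of $E$.
\end{itemize}
In particular, for every null set there is a Lipschitz map $\GG\to\R^r$ that is Pansu differentiable at none of its points.
\end{theorem}

\begin{theorem}\label{t:uds}
Every Carnot group $\GG$ of rank $r\ge2$ contains a null set $N$ such that every Lipschitz map $f:\GG\to\R^{r-1}$ is Pansu differentiable at some point of $N$.
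\end{theorem}

Thus the converse of Pansu's theorem holds for maps into $\R^m$ if and only if $m\ge r$. Theorem \ref{t:main} contains the theorem of \cite{DMMPR}. Indeed, if a measure charges a null set $E$, then some component of a map that is nowhere differentiable on $E$ fails to be differentiable on a set of positive measure, and this component can be composed with a horizontal line of any target group. For $\GG=\R^n$ our proof gives the announced converse of Rademacher's theorem, and to our knowledge the exact description in Theorem \ref{t:main} is new for every $n\ge2$. Theorem \ref{t:uds} answers the question of \cite{PS2}. For non-abelian targets we obtain the following.

\begin{corollary}\label{c:targets}
Let $\GG$ and $\HH$ be Carnot groups and let $r$ be the rank of $\GG$.
\begin{itemize}
\item[(i)] If the horizontal layer of $\HH$ contains an abelian subalgebra of dimension $r$, then every null $G_{\delta\sigma}$ subset of $\GG$ is the set of points of non-differentiability of a Lipschitz map $\GG\to\HH$.
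\item[(ii)] If $\HH$ has rank less than $r$, then every Lipschitz map $\GG\to\HH$ is Pansu differentiable at some point of the set $N$ of Theorem \ref{t:uds}.
\end{itemize}
\end{corollary}

The proof of Theorem \ref{t:main} uses neither decomposability bundles nor coverings of null sets by strips. In Section \ref{s:div} we construct uniformly small vector fields, with a universal Lipschitz bound, whose divergence equals $1$ near a given null set. The starting point, Lemma \ref{l:majorant}, is a variant of a theorem of Uy \cite{Uy}, and its proof by duality goes back to \cite{Uy,DO}. Jones had used Uy's theorem for the planar case of Laczkovich's mapping problem, which G\'asp\'ar \cite{Ga} has now solved in all dimensions by convex analysis. To make our fields differentiable at \emph{every} point, we average a Cantor family of fields whose singular sets are disjoint. This averaging is modelled on Zahorski's use of the Lusin--Menchoff theorem.

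These fields control only one linear functional of the gradient, and the other entries could accumulate under iteration. In Section \ref{s:main} we overcome this by choosing the functional at each step as the differential of a barrier function on the unit ball of $r\times r$ matrices. The gradient is then confined to the ball, and on the null set it cannot converge.

Theorem \ref{t:uds} is proved in Section \ref{s:uds}. From \cite{PrS}, which builds on \cite{LPT}, we take the use of a singular doubling measure and the scheme of maximising a perturbed quadratic energy over points of regular differentiability. The ingredient that handles arbitrary groups is Lemma \ref{l:liouville}, by which the relevant blow-ups depend only on the horizontal coordinates. No horizontal curve has to be deformed, and so the obstruction found in \cite{PS2} does not arise. The same lemma answers a question of \cite{DMMPR} on the sharpness of the decomposability bundle, see Remark \ref{r:bundle}.

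We do not treat the pairs $(\GG,\HH)$ that satisfy neither hypothesis of Corollary \ref{c:targets}, for instance maps of the first Heisenberg group into itself. We also make no attempt to minimise the size of $N$, whereas the sets of \cite{LPS,PS2} have Hausdorff dimension one.

\section*{List of notations}

\begin{tabular}{cl}
$r$, $Q$ & rank and homogeneous dimension of $\GG$\\
$d$, $B(x,\rho)$ & Carnot--Carath\'eodory distance and its open balls\\
$|E|$ & Haar measure of the set $E$\\
$\|A\|$, $|A|$ & operator norm and Hilbert--Schmidt norm of the matrix $A$\\
$\pi$, $\nabla$ & projection on the horizontal layer, horizontal gradient\\
$f_{x,\rho}$ & rescaling of $f$ at the point $x$ and scale $\rho$\\
$S$, $T$ & right inverse of the divergence and its gradient
\end{tabular}

\section{Notation and preliminaries}

\subsection{Carnot groups and Pansu differentiability}

We refer to \cite{BLU,LD} for the basic theory. Let $\GG$ be a Carnot group with stratified Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_{\mathfrak s}$ and dilations $\delta_\rho$. We identify $\GG$ with $\R^n$ through exponential coordinates adapted to the stratification, so that the Lebesgue measure is a left and right Haar measure and $|B(x,\rho)|=\rho^Q|B(0,1)|$. We fix an orthonormal basis $X_1,\dots,X_r$ of $V_1$, viewed as left-invariant vector fields, and denote by $d$ the associated geodesic distance. The map $\pi(x):=(x_1,\dots,x_r)$ is a $1$-Lipschitz homomorphism. For $v\in\R^r$ we write $\exp(v):=\exp(\sum_jv_jX_j)$, so that $d(x,x\exp(v))=|v|$. Matrices carry the scalar product $\langle A,A'\rangle:=\tr(A^TA')$. The letter $C$ denotes constants that depend only on $\GG$ and on auxiliary objects fixed once and for all.

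For a Lipschitz map $f:\GG\to\R^m$ we set
\[
f_{x,\rho}(y):=\rho^{-1}\big(f(x\,\delta_\rho y)-f(x)\big).
\]
A \emph{blow-up} of $f$ at $x$ is a locally uniform limit of $f_{x,\rho_k}$ with $\rho_k\to0$. By the Arzel\`a--Ascoli theorem, every sequence $\rho_k\to0$ has a subsequence along which the limit exists. The map $f$ is \emph{(Pansu) differentiable} at $x$ if it has a unique blow-up there and this has the form $L\pi$ for an $m\times r$ matrix $L$. In that case we write $\nabla f(x):=L$.

By Pansu's theorem, $f$ is differentiable almost everywhere, and $\nabla f$ agrees with the distributional gradient $(X_jf_i)_{ij}$. Conversely, a continuous map with bounded distributional gradient is Lipschitz, and $\Lip f=\operatorname{ess\,sup}\|\nabla f\|$.

We call $x$ a \emph{Lebesgue point} of a locally integrable map $F$, with value $L$, if $\fint_{B(x,\rho)}|F-L|\to0$ as $\rho\to0$. We denote by $\mathcal M$ the centred Hardy--Littlewood maximal operator, which is bounded on $L^2(\GG)$.

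\begin{lemma}\label{l:basic}
Let $f:\GG\to\R^m$ be Lipschitz.
\begin{itemize}
\item[(i)] The points where $f$ is not differentiable form a null $G_{\delta\sigma}$ set.
\item[(ii)] If $x$ is a Lebesgue point of $\nabla f$ with value $L$, then $f$ is differentiable at $x$ and $\nabla f(x)=L$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $f$ is differentiable at $x$ if and only if for every $k$ there are a rational matrix $L$ and $j\in\N$ such that $|f_{x,\rho}-L\pi|\le1/k$ on $B(0,1)$ for all $\rho\le1/j$. For fixed $k,L,j$ this is a closed condition on $x$. Together with Pansu's theorem this proves (i). In the situation of (ii) we have $\nabla f_{x,\rho}\to L$ in $L^1_{\rm loc}$. Hence every blow-up has gradient $L$ and vanishes at $0$, so it equals $L\pi$.
\end{proof}

\subsection{A right inverse of the divergence}

There are functions $K_1,\dots,K_r$, smooth away from $0$ and homogeneous of degree $1-Q$, such that $\sum_iX_iK_i$ is the Dirac mass at $0$. If $Q\ge3$, take the horizontal derivatives of the fundamental solution of $\sum_iX_i^2$, see \cite[Theorem 2.1]{Fo}. If $Q\le2$, then $\GG=\R^Q$ and $K_i$ is a multiple of $x_i|x|^{-Q}$. For $b\in L^1\cap L^\infty$ we define $Sb:\GG\to\R^r$ by
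\[
(Sb)_i(x):=(b*K_i)(x)=\int b(y)K_i(y^{-1}x)\,dy .
\]
For a test function $b$ we let $Tb:=\nabla Sb=b*k$, where $k:=(X_jK_i)_{ij}$. The distribution $k$ is smooth away from $0$ and homogeneous of degree $-Q$. Convolution with such a distribution is bounded on $L^2$ by \cite[Proposition 1.9]{Fo}, so $T$ extends to a bounded operator from $L^2(\GG)$ to $L^2(\GG;\R^{r\times r})$. It commutes with left translations and with dilations.

\begin{lemma}\label{l:T}
Let $b\in L^1(\GG)$ satisfy $0\le b\le1$.
\begin{itemize}
\item[(i)] $Sb$ is continuous, $|Sb|\le C\|b\|_{L^1}^{1/Q}$, $\nabla Sb=Tb$ in the sense of distributions, and $\tr Tb=b$.
\item[(ii)] If $b=1$ almost everywhere on $B(z,4\rho)$, then $Tb$ is continuous on $B(z,\rho)$ and its oscillation there is at most $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Splitting the integral at distance $t$ from $x$ gives $|Sb(x)|\le C(t\|b\|_{L^\infty}+t^{1-Q}\|b\|_{L^1})$ for all $b\in L^1\cap L^\infty$ and $t>0$. The bound in (i) follows by taking $t=\|b\|_{L^1}^{1/Q}$. The other claims in (i) follow by approximating $b$ in $L^1$ with uniformly bounded test functions.

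For (ii) we may assume that $z=0$ and $\rho=1$. Fix $\chi\in C^\infty_c(B(0,4))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,3)$. Then $T\chi$ is a fixed smooth function. The function $b-\chi$ vanishes on $B(0,3)$, so on $B(0,1)$ we have $T(b-\chi)(x)=\int(b-\chi)(y)k(y^{-1}x)\,dy$, which is continuous in $x$. Integrating $\nabla k$ along a geodesic gives $|k(y^{-1}x)-k(y^{-1})|\le Cd(0,y)^{-Q-1}$ for $x\in B(0,1)$ and $y\notin B(0,3)$. The right-hand side is integrable outside $B(0,3)$.
\end{proof}

\section{Vector fields with unit divergence near a null set}\label{s:div}

The goal of this section is the following result. Its main feature is that $C_0$ is independent of $E$ and $\eps$.

\begin{proposition}\label{p:div}
There is a constant $C_0=C_0(\GG)$ such that for every null set $E\subset\GG$ and every $\eps>0$ there is a Lipschitz map $u:\GG\to\R^r$, differentiable at every point, with the following properties:
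\begin{itemize}
\item[(i)] $|u|\le\eps$, $|\nabla u|\le C_0$ and $\tr\nabla u\ge0$ everywhere;
\item[(ii)] on an open set containing $E$, the gradient $\nabla u$ is continuous and $\tr\nabla u=1$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{l:majorant}
There is $C_0=C_0(\GG)$ such that for every measurable set $A\subset\GG$ of finite measure there is a function $b$ with
\[
\one_A\le b\le1,\qquad\int b\le2|A|,\qquad|Tb|\le C_0\ \text{ almost everywhere.}
\]
\end{lemma}

\begin{proof}
We may assume that $|A|>0$. The set $\mathscr C:=\{b:\one_A\le b\le1,\ \int b\le2|A|\}$ is convex and weakly compact in $L^2$. Suppose that $T(\mathscr C)$ does not meet the closed convex set $\{F'\in L^2(\GG;\R^{r\times r}):|F'|\le C_0\}$. By the Hahn--Banach theorem there is $F\in L^2(\GG;\R^{r\times r})$ such that
\begin{equation}\label{e:sep}
C_0\|F\|_{L^1}<\int\langle F,Tb\rangle\qquad\text{for every }b\in\mathscr C.
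\end{equation}
In particular $0<\|F\|_{L^1}<\infty$.

We use the Calder\'on--Zygmund decomposition of $F$ at height $\lambda$, see \cite[Chapter I, \S4]{St}. It gives $F=F_0+\sum_{j\ge1}F_j$, where the $F_j$ with $j\ge1$ have mean zero and are carried by pairwise disjoint sets contained in balls $B(z_j,\rho_j)$. Moreover, for some $c=c(\GG)$,
\[
|F_0|\le c\lambda,\qquad\sum_{j\ge0}\|F_j\|_{L^1}\le c\|F\|_{L^1},\qquad\sum_{j\ge1}|B(z_j,\rho_j)|\le c\|F\|_{L^1}/\lambda.
\]
Take $\lambda:=4^Qc\|F\|_{L^1}/|A|$ and let $b$ be the indicator function of $A\cup\bigcup_jB(z_j,4\rho_j)$. Then $b\in\mathscr C$. Since $T$ is bounded on $L^2$,
\[
\int\langle F_0,Tb\rangle\le C(\lambda\|F\|_{L^1})^{1/2}|A|^{1/2}\le C\|F\|_{L^1}.
\]
For $j\ge1$, Lemma \ref{l:T}(ii) and $\int F_j=0$ give $\int\langle F_j,Tb\rangle\le C\|F_j\|_{L^1}$. The series $\sum_{j\ge1}F_j$ converges in $L^2$, because its terms are carried by disjoint sets and its sum $F-F_0$ is in $L^2$. Therefore $\int\langle F,Tb\rangle\le C\|F\|_{L^1}$, which contradicts \eqref{e:sep} if $C_0\ge C$.
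\end{proof}

Lemma \ref{l:majorant} yields a field $Sb$ that may fail to be differentiable on a null set. We shall remove these points by averaging, and for this we need solutions that change little when $A$ is enlarged. Fix $\eta>0$. For a measurable set $A$ with $|A|\le\eta$ let
\[
\K_A:=\Big\{b\in L^2:\ \one_A\le b\le1,\ \int b\le2\eta,\ |Tb|\le C_0\Big\}.
\]
This set is closed and convex, and it is nonempty by Lemma \ref{l:majorant}. Let $b_A$ be its element of least $L^2$ norm. If $A\subset A'$, then $\K_{A'}\subset\K_A$. Hence $\int b_A(b_{A'}-b_A)\ge0$, that is,
\begin{equation}\label{e:proj}
\|b_{A'}-b_A\|_{L^2}^2\le\|b_{A'}\|_{L^2}^2-\|b_A\|_{L^2}^2.
\end{equation}

\begin{definition}
A set $A$ with $|A|<\eta$ is \emph{stable} if $\|b_{A'}-b_A\|_{L^2}\to0$ as $|A'\setminus A|\to0$ with $A'\supset A$.
\end{definition}

\begin{lemma}\label{l:stable}
Every measurable set $A_0$ with $|A_0|<\eta$ is contained in stable sets $A$ with $|A\setminus A_0|$ arbitrarily small.
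\end{lemma}

\begin{proof}
The sets $A\supset A_0$ with $|A|\le\eta$, taken modulo null sets, form a complete metric space with distance $|A\triangle A'|$. If $A_j\to A$ in this space, then every weak limit point of the bounded sequence $(b_{A_j})$ belongs to $\K_A$. Therefore $A\mapsto\|b_A\|_{L^2}^2$ is lower semicontinuous. By Baire's theorem its points of continuity are dense, and by \eqref{e:proj} those of measure less than $\eta$ are stable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:div}]
By Lemma \ref{l:T}(i) we can fix $\eta$ so that $|Sb|\le\eps$ whenever $0\le b\le1$ and $\int b\le2\eta$. Let $A_\emptyset$ be a stable set containing an open set $U\supset E$.

\step{1} We assign a stable set $A_w$ to every finite binary word $w$. Write $b_w:=b_{A_w}$, and let $w^-$ be the word $w$ without its last letter. If $w$ has length $j\ge1$, we let $Z_w$ be the set of points $x$ that are not Lebesgue points of $Tb_w$ or that satisfy $\mathcal M(Tb_w-Tb_{w^-})(x)>2^{-j}$. We require that
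\begin{itemize}
\item[(a)] $A_w\supset A_{w^-}$ and $\|b_w-b_{w^-}\|_{L^2}\le2^{-j}$;
\item[(b)] if $w<w'$ are words of length $j$, in lexicographic order, then $Z_w$ lies in the interior of $A_{w'}$.
\end{itemize}
Suppose that the words of length $j-1$ have been treated, and let $w_1<\dots<w_J$ be the words of length $j$. For any choice of $A_w$ we have $|Z_w|\le C4^j\|b_w-b_{w^-}\|_{L^2}^2$. Since the sets $A_{w^-}$ are stable, we can choose positive numbers $\gamma_J,\gamma_{J-1},\dots,\gamma_1$, in this order, with the following property. If $A_{w_i}$ is any set containing $A_{w_i^-}$ with $|A_{w_i}\setminus A_{w_i^-}|<\gamma_i$, then $|A_{w_i}|<\eta$, condition (a) holds for $w_i$, and $|Z_{w_i}|<\gamma_l/J$ for all $l>i$.

We now choose the sets in the order $i=1,\dots,J$. The union of the $Z_{w_l}$ with $l<i$ has measure less than $\gamma_i$, so it lies in an open set $O_i$ with $|O_i|<\gamma_i$. By Lemma \ref{l:stable} there is a stable set $A_{w_i}\supset A_{w_i^-}\cup O_i$ with $|A_{w_i}\setminus A_{w_i^-}|<\gamma_i$. This gives (a) and (b).

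\step{2} For $t\in\{0,1\}^\N$ let $t|j$ be its initial word of length $j$. By (a) the limit $b_t:=\lim_jb_{t|j}$ exists in $L^2$, depends continuously on $t$, and belongs to $\K_{A_{t|j}}$ for every $j$. We claim that every $x\in\GG$ is a Lebesgue point of $Tb_t$ for all $t$ with at most one exception.

Suppose first that $x\notin Z_{t|j}$ for all large $j$. For such $j$ the point $x$ is a Lebesgue point of $Tb_{t|j}$, the corresponding values form a Cauchy sequence, and $\mathcal M(Tb_t-Tb_{t|j})(x)\le2^{-j}$. Hence $x$ is a Lebesgue point of $Tb_t$.

Thus, if $x$ is not a Lebesgue point of $Tb_t$, then $x\in Z_{t|j}$ for infinitely many $j$. Given $t'>t$, choose such a $j$ with $t'|j>t|j$. By (b) we have $b_{t'}=1$ near $x$, so $Tb_{t'}$ is continuous near $x$ by Lemma \ref{l:T}(ii). Hence no $t'>t$ is exceptional for $x$, and the claim follows.

\step{3} Let $dt$ be the uniform product measure on $\{0,1\}^\N$ and set $b:=\int b_t\,dt$. Then $b\in\K_{A_\emptyset}$ and $Tb=\int Tb_t\,dt$. Fix $x\in\GG$ and let $L_t$ be the value of $Tb_t$ at $x$. By Step 2 it is defined for almost every $t$, and it is measurable in $t$, being a limit of averages. With $L:=\int L_t\,dt$, dominated convergence gives
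\[
\fint_{B(x,\rho)}|Tb-L|\le\int\fint_{B(x,\rho)}|Tb_t-L_t|\,dt\to0\qquad\text{as }\rho\to0.
\]
So every point is a Lebesgue point of $Tb$. By Lemmas \ref{l:T}(i) and \ref{l:basic}(ii), the map $u:=Sb$ is Lipschitz and everywhere differentiable, and it satisfies (i). Since $b=1$ on $U$, Lemma \ref{l:T} also gives (ii).
\end{proof}

\section{Lipschitz maps with prescribed non-differentiability set}\label{s:main}

We shall deduce Theorem \ref{t:main} from its uniform version for $G_\delta$ sets.

\begin{proposition}\label{p:gdelta}
Let $E\subset\GG$ be a null $G_\delta$ set. There is a $1$-Lipschitz map $f:\GG\to\R^r$, differentiable at every point of $\GG\setminus E$, with the following property. For every $x\in E$ there is a unit vector $v\in\R^r$ such that the quotients $t^{-1}(f(x\exp(tv))-f(x))$ have two limit points, as $t\downarrow0$, at distance at least $1/6$.
\end{proposition}

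We fix $E$ and call a map $\GG\to\R^r$ \emph{admissible} if it is Lipschitz, it is differentiable everywhere, and its gradient is continuous on an open set containing $E$. Sums of two admissible maps are admissible.

\subsection{Localisation and the barrier function}

\begin{lemma}\label{l:local}
Let $\rho:\GG\to[0,1]$ be $1$-Lipschitz with $O:=\{\rho>0\}\supset E$. Let $M:O\to\R^{r\times r}$ be bounded and continuous, and let $\gamma>0$. Then there are an admissible map $g$ and a map $W:O\to\R^{r\times r}$ such that
\begin{itemize}
\item[(i)] $|g|\le\gamma\rho^2$ on $\GG$, and $\nabla g=0$ on $\GG\setminus O$;
\item[(ii)] $|\nabla g-MW|\le\gamma$, $|W|\le C_0$ and $\tr W\ge0$ on $O$, and $\tr W=1$ on $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\chi_j)_{j\ge1}$ be a smooth, locally finite partition of unity on $O$. We take the supports compact and so small that $|M-M_j|\le\gamma/(2C_0)$ on $\supp\chi_j$, for some constant matrices $M_j$. By Proposition \ref{p:div} we can choose fields $u_j$ so small that $|M_ju_j|\le\gamma\rho^2$ on $\supp\chi_j$ and $|M_ju_j|\,|\nabla\chi_j|\le2^{-j-1}\gamma$ everywhere. Set
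\[
g:=\sum_j\chi_jM_ju_j,\qquad W:=\sum_j\chi_j\nabla u_j.
\]
On $O$ the sums are locally finite, so $g$ is differentiable there, and (ii) follows from the product rule. For the same reason $\nabla g$ is continuous near each point of $E$.

Clearly $|g|\le\gamma\rho^2$. If $x\notin O$, this gives $|g(y)|\le\gamma d(x,y)^2$, so $g$ is differentiable at $x$ with $\nabla g(x)=0$. Finally, $g$ is continuous, vanishes outside $O$, and is locally Lipschitz in $O$ with a uniform constant. Restricting it to geodesics shows that it is Lipschitz.
\end{proof}

\begin{lemma}\label{l:barrier}
Let $A_0\in\R^{r\times r}$ satisfy $\|A_0\|\le1$. There is a smooth function $\Phi$ on $\{A\in\R^{r\times r}:\|A\|<1\}$, bounded above and tending to $-\infty$ as $\|A\|\to1$, whose gradient $D\Phi(A)$ is an invertible matrix whenever $\|A-A_0\|\le1/5$.
\end{lemma}

\begin{proof}
Write $A_0=JP$, with $J$ orthogonal and $P$ symmetric, $0\le P\le I$. Let
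\[
\Phi(A):=\log\det(I-A^TA)-\langle J,A\rangle,\qquad\text{so that}\qquad D\Phi(A)=-2A(I-A^TA)^{-1}-J.
\]
Only the invertibility needs a proof. With $\tilde A:=J^TA$ we have
\[
-J^TD\Phi(A)(I-A^TA)=2\tilde A+I-\tilde A^T\tilde A.
\]
Suppose that $\|\tilde A-P\|=\|A-A_0\|\le1/5$, and let $z$ be a unit vector. Since $|Pz|^2\le Pz\cdot z\le1$,
\[
2\tilde Az\cdot z+1-|\tilde Az|^2\ge2Pz\cdot z-\tfrac25+1-\big(|Pz|+\tfrac15\big)^2\ge1-\tfrac25-\tfrac25-\tfrac1{25}>0.\qedhere
\]
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{p:gdelta}]
Write $E=\bigcap_{k\ge0}U_k$ with $U_k$ open. We construct admissible maps $f_0:=0$ and $f_{k+1}:=f_k+g_k$ with $\sup_\GG\|\nabla f_k\|<1$.

\step{1} We describe the form of the increments. Given $f_k$, choose an open set $O_k$ on which $\nabla f_k$ is continuous, with $E\subset O_k\subset U_k\cap O_{k-1}$, where $O_{-1}:=\GG$. Let $\rho_k(x)$ be the supremum of those $t\in[0,2^{-k}]$ for which $B(x,t)\subset O_k$ and the oscillation of $\nabla f_k$ on $B(x,t)$ is at most $2^{-k}$. The function $\rho_k$ is $1$-Lipschitz and $\{\rho_k>0\}=O_k$.

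The map $g_k$ will be given by Lemma \ref{l:local} with $\rho:=\min_{j\le k}\rho_j$, so that $O=O_k$, and with some $\gamma\le2^{-k}$. Whatever the remaining choices are, $f_k$ then converges uniformly to a $1$-Lipschitz map $f$, and
\begin{equation}\label{e:tail}
|f-f_k|\le2\rho_k^2\qquad\text{for every }k.
\end{equation}

\step{2} We divide the indices into consecutive finite blocks, and assign to the blocks the terms of a sequence that is dense in $\{\|A\|\le1\}$. We claim that a block with assigned matrix $A_0$ can be constructed so that
\begin{equation}\label{e:escape}
\text{for every $x\in E$ there is an index $k$ in the block with }\|\nabla f_k(x)-A_0\|>1/6.
\end{equation}
Let $k_0$ be the first index of the block and let $\Phi$ be given by Lemma \ref{l:barrier}. Choose a continuous function $\psi:\R^{r\times r}\to[0,1]$ with $\psi(A)=1$ if $\|A-A_0\|\le1/6$ and $\psi(A)=0$ if $\|A-A_0\|\ge1/5$. Set
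\[
\Psi(A):=\psi(A)\big(D\Phi(A)^T\big)^{-1},
\]
with $\Psi(A):=0$ where $\psi(A)=0$. Then $\Psi$ is continuous on $\{\|A\|<1\}$, and $\langle D\Phi(A),\Psi(A)W\rangle=\psi(A)\tr W$ for every matrix $W$.

The number $a:=\inf_\GG\Phi(\nabla f_{k_0})$ is finite, and $\mathscr A:=\{\Phi\ge a-1\}$ is a compact subset of $\{\|A\|<1\}$. By Taylor's formula there are $\theta_0,C_1>0$ with the following property. If $A\in\mathscr A$, $|W|\le C_0$, $0<\theta\le\theta_0$ and $|A'-A-\theta\Psi(A)W|\le\theta^2$, then $\|A'\|<1$ and
\begin{equation}\label{e:taylor}
\Phi(A')\ge\Phi(A)+\theta\psi(A)\tr W-C_1\theta^2.
\end{equation}
Fix an integer $l>\sup\Phi-a+1$, and then $\theta\le\theta_0$ such that $1/\theta$ is an integer and $C_1l\theta\le1$. The block consists of the indices $k_0\le k<k_1:=k_0+l/\theta$. For each of them we apply Lemma \ref{l:local} with
\[
M:=\theta\,\Psi(\nabla f_k),\qquad\gamma:=\min\{\theta^2,2^{-k}\}.
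\]
On $O_k$ we can use \eqref{e:taylor} with $\tr W\ge0$, while outside $O_k$ the gradient does not change. By induction on $k\le k_1$ we obtain
\[
\Phi(\nabla f_k)\ge a-C_1\theta^2(k-k_0)\ge a-1\qquad\text{everywhere.}
\]
So $\nabla f_k$ takes values in $\mathscr A$. This shows that $M$ is bounded and that $\sup_\GG\|\nabla f_k\|<1$, as the construction requires.

If \eqref{e:escape} failed at some $x\in E$, we would have $\psi(\nabla f_k(x))\tr W(x)=1$ at each of the $l/\theta$ steps. Summing \eqref{e:taylor} would give $\Phi(\nabla f_{k_1}(x))\ge a+l-1>\sup\Phi$, which is impossible.

\step{3} If $x\notin E$, then $\rho_k(x)=0$ for some $k$. By \eqref{e:tail} we have $|f(y)-f_k(y)|\le2d(x,y)^2$ for all $y$. As $f_k$ is differentiable at $x$, so is $f$.

Now let $x\in E$ and $t_k:=\rho_k(x)\in(0,2^{-k}]$. For every unit vector $v$, the definition of $\rho_k$ gives
\[
|f_k(x\exp(t_kv))-f_k(x)-t_k\nabla f_k(x)v|\le2^{-k}t_k.
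\]
Since $\rho_k(x\exp(t_kv))\le2t_k$, it follows from \eqref{e:tail} that
\begin{equation}\label{e:quot}
\Big|\frac{f(x\exp(t_kv))-f(x)}{t_k}-\nabla f_k(x)v\Big|\le11\cdot2^{-k}.
\end{equation}
Let $L$ be a limit point of the sequence $\nabla f_k(x)$. Applying \eqref{e:escape} along blocks whose assigned matrices converge to $L$, we find a second limit point $L'$ with $\|L-L'\|\ge1/6$. We conclude by \eqref{e:quot}, choosing $v$ with $|Lv-L'v|\ge1/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:basic}(i), (ii) implies (i). For the converse we may assume that $m=r$, and we sum a rapidly convergent series as in \cite{FP}. Write $E=\bigcup_{j\ge1}E_j$ with $E_j$ null $G_\delta$ sets. Let $f^j$ be given by Proposition \ref{p:gdelta} for $E_j$, normalised by $f^j(0)=0$, and set $f:=\sum_j100^{-j}f^j$.

At a point outside $E$ all terms are differentiable and the Lipschitz constants of the tails tend to zero, so $f$ is differentiable. If $x\in E$, let $j$ be the first index with $x\in E_j$. The earlier terms are differentiable at $x$, and the sum of the later ones has Lipschitz constant at most $100^{-j}/99$. Since $1/6>2/99$, the difference quotients of $f$ at $x$ fail to converge in some horizontal direction.

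The last assertion of the theorem follows because every null set lies in a null $G_\delta$ set.
\end{proof}

\section{Optimality of the dimension of the target}\label{s:uds}

We now turn to Theorem \ref{t:uds}. In this section $m:=r-1\ge1$, and $f:\GG\to\R^m$ is a fixed $1$-Lipschitz map. We write $\pi(x)=(x',x_r)$ with $x'\in\R^m$. For $\tau\in\R^m$ with $|\tau|\le1$ we set
\[
\ell_\tau(x):=x_r-\tau\cdot x',\qquad\WW_\tau:=\{\ell_\tau=0\},\qquad Y_j^\tau:=X_j+\tau_jX_r\quad(j=1,\dots,m).
\]
The map $\ell_\tau$ is a homomorphism. The Lie algebra of $\WW_\tau$ is spanned by the $Y^\tau_j$ and $[\mathfrak g,\mathfrak g]$. We let $D^\tau f(x)$ be the $m\times m$ matrix whose $j$-th column is the derivative of $s\mapsto f(x\exp(sY_j^\tau))$ at $s=0$, or zero if this derivative does not exist. Note that $|D^\tau f|\le2m$.

\subsection{Singular doubling measures and regular triples}

Fix a doubling measure $\mu$ on $\R$ that is carried by a Borel set $N_0$ of Lebesgue measure zero; such measures exist by \cite{BA}. Let $N\subset\GG$ be a null $G_\delta$ set containing $\ell_\tau^{-1}(N_0)$ for every $\tau\in\mathbb Q^m$ with $|\tau|\le1$. The set $N$ does not depend on $f$.

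In the linear coordinates obtained by replacing $x_r$ with $\ell_\tau(x)$, let $\nu_\tau$ be the product of $\mu$, in the variable $\ell_\tau$, and of the Lebesgue measure in the other $n-1$ variables. In these coordinates, left and right translations are triangular with unit diagonal and shift $\ell_\tau$ by a constant. This has two consequences.

First, $\nu_\tau$ is invariant under the flows $y\mapsto y\exp(sY_j^\tau)$. Hence the derivatives that define $D^\tau f$ exist $\nu_\tau$-almost everywhere, and
\begin{equation}\label{e:parts}
\int\varphi\,Y_j^\tau w\,d\nu_\tau=-\int w\,Y_j^\tau\varphi\,d\nu_\tau\qquad\text{for $w$ Lipschitz and }\varphi\in C_c^\infty(\GG).
\end{equation}

Second, the image of $\nu_\tau$ under $y\mapsto\delta_{1/\rho}(x^{-1}y)$ is a measure of the same form, with $\mu$ replaced by a multiple of an affine image of $\mu$. Comparing the unit ball with coordinate boxes, we see that $\nu_\tau$ is doubling on $(\GG,d)$, with a constant independent of $\tau$. In particular the Lebesgue differentiation theorem holds for $\nu_\tau$, see \cite[Chapter 1]{He}.

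In the next lemma, differentiability along $r-1$ horizontal directions is upgraded to a whole vertical hyperplane. The use of the adjoint action is in the spirit of \cite{AKL}.

\begin{lemma}\label{l:liouville}
Let $g:\GG\to\R^m$ be $1$-Lipschitz and let $A\in\R^{m\times m}$. Suppose that $g(y\exp(sY_j^\tau))=g(y)+sAe_j$ for all $y$, $s$ and $j$. Then $g(y)=Ay'+h(\ell_\tau(y))$ for a $1$-Lipschitz map $h:\R\to\R^m$.
\end{lemma}

\begin{proof}
Let $g_0(y):=g(y)-Ay'$, and let $\mathfrak h$ be the space of those $Z\in\mathfrak g$ for which $Zg_0=0$ in the sense of distributions. Equivalently, $g_0$ is invariant under right multiplication by $\exp(\R Z)$. For $Z\in\mathfrak h$ and $X\in V_1$,
\[
\big|g_0\big(y\exp(t\,\mathrm{Ad}_{\exp(sZ)}X)\big)-g_0(y)\big|=\big|g_0\big(y\exp(sZ)\exp(tX)\big)-g_0\big(y\exp(sZ)\big)\big|\le\Lip(g_0)\,|t|\,|X|.
\]
Hence the distribution
\[
(\mathrm{Ad}_{\exp(sZ)}X)g_0=\sum_{k\ge0}\frac{s^k}{k!}(\mathrm{ad}_Z^kX)g_0
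\]
is bounded in $L^\infty$ uniformly in $s\in\R$. Its action on a test function is a bounded polynomial in $s$, hence a constant, and so $[Z,X]\in\mathfrak h$.

Since $V_1$ generates $\mathfrak g$, the space $\mathfrak h$ is an ideal. It contains $Y_1^\tau,\dots,Y^\tau_m$, so $\mathfrak g/\mathfrak h$ is generated by one element and is abelian. Therefore $\mathfrak h$ contains the Lie algebra of $\WW_\tau$, and $g_0$ is constant on the level sets of $\ell_\tau$. The conclusion holds with $h(t):=g(\exp(tX_r))$.
\end{proof}

\begin{definition}
A \emph{triple} is an element $P=(x,\tau,A)$ of $\GG\times\R^m\times\R^{m\times m}$ with $|\tau|\le1$ and $|A|\le2m$. Its \emph{defect} at scale $\rho>0$ is
\[
\omega(x,\tau,A;\rho):=\frac1\rho\sup_{y,z\in B(x,\rho)}\Big(|f(y)-f(z)-A(y'-z')|-|\ell_\tau(y)-\ell_\tau(z)|\Big).
\]
The triple is \emph{regular} if $\omega(P;\rho)\to0$ as $\rho\to0$.
\end{definition}

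The function $\omega$ is continuous, $0\le\omega\le2+4m$, and
\begin{gather}
|\omega(x,\tau,A;\rho)-\omega(x,\tilde\tau,\tilde A;\rho)|\le2|\tau-\tilde\tau|+2|A-\tilde A|,\label{e:omega1}\\
\rho\,\omega(y,\tau,A;\rho)\le\tilde\rho\,\omega(x,\tau,A;\tilde\rho)\qquad\text{if }B(y,\rho)\subset B(x,\tilde\rho).\label{e:omega2}
\end{gather}
If $(x,\tau,A)$ is regular, then every blow-up of $f$ at $x$ has the form
\begin{equation}\label{e:blowup}
g(y)=Ay'+h(\ell_\tau(y)),\qquad\text{with $h:\R\to\R^m$ $1$-Lipschitz and $h(0)=0$.}
\end{equation}

\begin{lemma}\label{l:compact}
For every $s>0$ there is $\eta(s)\in(0,1)$ with the following property. If $(x,\tau,A)$ is a triple, $\rho>0$, and
\[
\fint_{B(x,t)}|D^\tau f-A|^2\,d\nu_\tau\le\eta(s)\qquad\text{for all }0<t\le\rho/\eta(s),
\]
then $\omega(x,\tau,A;\rho)\le s$. In particular, for every $\tau$ the triple $(y,\tau,D^\tau f(y))$ is regular for $\nu_\tau$-almost every $y$.
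\end{lemma}

\begin{proof}
Suppose that no value of $\eta(s)$ works, and let $(x_k,\tau_k,A_k)$ and $\rho_k$ be a counterexample for the value $1/k$. Along a subsequence, $\tau_k\to\tau$, $A_k\to A$, and $f_k:=f_{x_k,\rho_k}\to g$ locally uniformly. Let $\lambda_k$ be the corresponding rescaling of $\nu_{\tau_k}$, normalised by $\lambda_k(B(0,1))=1$. These measures are uniformly doubling, so the measure of each fixed ball is bounded above and below by positive constants independent of $k$.

Fix $R>0$, $t\in\R$ and $j$. Integrating along the flow of $Y_j^{\tau_k}$, which preserves $\lambda_k$, we obtain
\[
\int_{B(0,R)}\big|f_k(y\exp(tY_j^{\tau_k}))-f_k(y)-tA_ke_j\big|\,d\lambda_k(y)\le|t|\int_{B(0,R+2|t|)}|D^{\tau_k}f_k-A_k|\,d\lambda_k\to0.
\]
The integrands on the left converge locally uniformly to a continuous function, which must therefore vanish. Thus $g$ satisfies the hypothesis of Lemma \ref{l:liouville}, and so
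\[
|g(y)-g(z)-A(y'-z')|\le|\ell_\tau(y)-\ell_\tau(z)|\qquad\text{for all }y,z.
\]
This forces $\omega(x_k,\tau_k,A_k;\rho_k)\to0$, a contradiction. The last assertion follows from the Lebesgue differentiation theorem.
\end{proof}

\begin{remark}\label{r:bundle}
It is asked at the end of \cite[Section 6]{DMMPR} whether the decomposability bundle $V(\nu,\cdot)$ contains all the directions along which real-valued Lipschitz functions are differentiable $\nu$-almost everywhere. This fails for $\nu=\nu_0$ in the first Heisenberg group. By Lemma \ref{l:compact}, every Lipschitz function is differentiable along the vertical plane $\WW_0$ at $\nu_0$-almost every point. On the other hand, $\nu_0$ is carried by a null set, so $V(\nu_0,x)\neq\GG$ almost everywhere by Theorem \ref{t:main} and \cite[Theorem 1.2]{DMMPR}. Since $V(\nu_0,x)$ is generated by its horizontal part \cite[Section 3]{DMMPR}, it is contained in a horizontal line.
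\end{remark}

\subsection{Points of differentiability in the null set}

\begin{proof}[Proof of Theorem \ref{t:uds}]
Let $\D$ be the set of regular triples $(x,\tau,A)$ with $x\in N$. By Lemma \ref{l:compact},
\begin{equation}\label{e:competitors}
(y,\tau,D^\tau f(y))\in\D\qquad\text{for $\nu_\tau$-almost every $y$, whenever $\tau\in\mathbb Q^m$ and $|\tau|\le1$.}
\end{equation}
Write $N=\bigcap_{i\ge0}U_i$ with $U_i$ open. For $i\ge0$ we set
\[
s_i:=2^{-i},\quad\eta_i:=\eta(s_i),\quad\lambda_i:=2^{-i-2},\quad\sigma_i:=c_02^{-i}s_i^2\eta_i,\quad\eps_i:=\tfrac12\min\{\lambda_is_i^2,\sigma_is_i\},
\]
where $c_0>0$ depends only on $\GG$ and $\mu$ and is fixed in Step 4. Note that $\sum_i\lambda_i=1/2$. Let $\kappa:=6m$ and $\Lambda:=4(2m+\kappa\sqrt m)^2$, and define
\[
\E_0(x,\tau,A):=|A+\kappa I|^2-\Lambda|\tau|^2.
\]

\step{1} We construct a maximiser of a perturbation of $\E_0$. To this end we define inductively functions $\E_i$, bounded above, and triples $P_i=(x_i,\tau_i,A_i)\in\D$ such that
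\[
\E_i(P_i)\ge\sup_\D\E_i-\eps_i,\qquad 0\le\E_0(P_0)\le\E_1(P_1)\le\dots
\]
We can choose $P_0$ because, by \eqref{e:competitors}, $\D$ contains triples with $\tau=0$.

Given $P_i$, choose $\rho_i\in(0,s_i]$ such that $\overline{B(x_i,\rho_i)}\subset U_i$ and $\omega(P_i;\rho)\le s_i$ for all $\rho\le\rho_i$. Define
\begin{gather*}
\Omega_i(x):=\Big(\sup_{\rho\le\rho_i}\omega(x,\tau_i,A_i;\rho)-7s_i\Big)^+,\\
F_i(x,\tau,A):=\lambda_i\big(|\tau-\tau_i|^2+|A-A_i|^2\big)+\sigma_i\Omega_i(x)+\sigma_i\min\{1,d(x,x_i)/\rho_i\},
\end{gather*}
and set $\E_{i+1}:=\E_i-F_i$. The function $F_i$ is nonnegative and lower semicontinuous. Since $F_i(P_i)=0$, we have $\E_{i+1}(P_i)=\E_i(P_i)$, and so $P_{i+1}$ can be chosen as required.

For $j>i$ we have $\E_{i+1}(P_j)\ge\E_j(P_j)\ge\E_i(P_i)\ge\E_i(P_j)-\eps_i$, that is, $F_i(P_j)\le\eps_i$. Hence $(P_j)$ converges to a triple $P=(x,\tau,A)$, and for every $i$
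\begin{equation}\label{e:limit}
|\tau-\tau_i|\le s_i,\qquad|A-A_i|\le s_i,\qquad\Omega_i(x)\le s_i,\qquad d(x,x_i)\le\rho_i.
\end{equation}
It follows that $x\in N$. By \eqref{e:omega1} we also get $\omega(P;\rho)\le12s_i$ for $\rho\le\rho_i$. Thus $P\in\D$. Moreover $\E_0(P_j)\ge0$ for all $j$, so $|\tau|\le1/2$ by the choice of $\Lambda$.

Let $\E:=\E_0-\sum_iF_i$. Each $\E_i$ is upper semicontinuous, so $\E_i(P)\ge\limsup_j\E_i(P_j)\ge\lim_j\E_j(P_j)$. Therefore
\[
\E(P)\ge\lim_j\E_j(P_j)=\lim_j\sup_\D\E_j\ge\sup_\D\E,
\]
and $P$ maximises $\E$ on $\D$. Expanding the quadratic terms, we find that every $(y,\tau+\theta,A+H)\in\D$ satisfies
\begin{equation}\label{e:max}
\langle M,H\rangle+\beta\cdot\theta+\tfrac12|H|^2\le(\Lambda+\tfrac12)|\theta|^2+\sum_i\sigma_i\big(\Omega_i(y)-\Omega_i(x)\big)+\zeta(y).
\end{equation}
Here $\zeta$ is a continuous function with $\zeta(x)=0$, which accounts for the distance terms, and
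\[
M:=2\kappa I+2A-2\sum_i\lambda_i(A-A_i),\qquad\beta:=-2\Lambda\tau-2\sum_i\lambda_i(\tau-\tau_i).
\]
The $m\times m$ matrix $M$ is invertible, because $|M-2\kappa I|\le8m<2\kappa$.

Let now $g$ be any blow-up of $f$ at $x$, written as in \eqref{e:blowup}. Let $t_0$ be any point where $h$ is differentiable, and let $p:=h'(t_0)$. We shall prove that
\begin{equation}\label{e:euler}
M^Tp+\beta=0.
\end{equation}
This suffices to conclude. Indeed, \eqref{e:euler} says that $h'=p_0:=-(M^T)^{-1}\beta$ almost everywhere. Hence every blow-up of $f$ at $x$ equals $y\mapsto Ay'+\ell_\tau(y)p_0$, and $f$ is differentiable at $x\in N$.

\step{2} We find balls near $x$ on which $f$ is almost linear. Let $g=\lim_jf_{x,t_j}$ with $t_j\to0$, and let $z:=\exp(t_0X_r)$. As $k\to\infty$, the maps $g_{z,1/k}$ converge locally uniformly to
\[
L(y):=Ay'+\ell_\tau(y)p.
\]
Set $\bar\omega(\rho):=\sup_{\tilde\rho\le\rho}\omega(P;\tilde\rho)$, which tends to $0$ with $\rho$. For an index $j=j(k)$ put
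\[
z_k:=x\,\delta_{t_j}z,\qquad a_k:=t_j/k,\qquad d_k:=(|t_0|+1)t_j.
\]
Then $B_k:=B(z_k,a_k)\subset B(x,d_k)$ and $f_{z_k,a_k}=(f_{x,t_j})_{z,1/k}$, while the ratio $d_k/a_k$ does not depend on $j$. Choosing $j(k)$ large enough, we obtain
\begin{equation}\label{e:diag}
d_k\to0,\qquad f_{z_k,a_k}\to L\ \text{ uniformly on }B(0,1),\qquad\frac{d_k}{a_k}\,\bar\omega(2d_k)\to0.
\end{equation}

Given $s>0$, choose $\rho_*>0$ with $2\bar\omega(2\rho_*)\le s$. We claim that for every $c>0$ and all sufficiently large $k$,
\begin{equation}\label{e:large}
\omega(y,\tau,A;\rho)\le s\qquad\text{whenever }y\in B_k\text{ and }ca_k\le\rho\le\rho_*.
\end{equation}
If $\rho\ge d_k$, this follows from \eqref{e:omega2}, because $B(y,\rho)\subset B(x,2\rho)$. If $\rho<d_k$, then $B(y,\rho)\subset B(x,2d_k)$. In this case \eqref{e:omega2} bounds the defect by $2d_k\bar\omega(2d_k)/(ca_k)$, which tends to $0$.

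\step{3} We tilt the hyperplane. Fix $\theta\in\R^m$ with $|\theta|<1/2$ and $\tilde\tau:=\tau+\theta\in\mathbb Q^m$, and set
\[
\nu:=\nu_{\tilde\tau},\qquad H(y):=D^{\tilde\tau}f(y)-A.
\]
Let $\varphi\in C_c^\infty(B(0,1))$ be a fixed function with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,1/2)$. Put $\varphi_k(y):=\varphi(\delta_{1/a_k}(z_k^{-1}y))$, and let $\mathsf P_k$ be the probability measure proportional to $\varphi_k\nu$. Since $\nu$ is doubling,
\begin{equation}\label{e:doubling}
\nu(B(z_k,2a_k))\le C\int\varphi_k\,d\nu.
\end{equation}
By \eqref{e:diag}, the map $w_k(y):=f(y)-f(z_k)-L(z_k^{-1}y)$ satisfies $\sup_{B_k}|w_k|=o(a_k)$. Since $Y_j^{\tilde\tau}\ell_\tau=\theta_j$, we have $Y_j^{\tilde\tau}w_k=He_j-\theta_jp$ at $\nu$-almost every point. Thus \eqref{e:parts} and \eqref{e:doubling} give
\begin{equation}\label{e:mean}
\int H\,d\mathsf P_k\to p\,\theta^T.
\end{equation}
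Passing to a subsequence, we may assume that $V:=\lim_k\int|H|^2\,d\mathsf P_k$ exists.

We claim that for every $i$
\begin{equation}\label{e:penalty}
\limsup_{k\to\infty}\int\big(\Omega_i(y)-\Omega_i(x)\big)\,d\mathsf P_k(y)\le C_2\Big(\frac V{\eta_i}+\frac{|\theta|^2}{s_i^2}\Big),
\end{equation}
where $C_2$ depends only on $\GG$ and $\mu$. As $0\le\Omega_i\le2+4m$, we may assume that $|\theta|\le s_i$. Fix $c\in(0,1)$, and let $\Sigma_k$ be the set of those $y\in B_k$ for which
\[
\fint_{B(y,t)}|H|^2\,d\nu>\eta_i\qquad\text{for some }t\le ca_k.
\]

Consider first a point $y\in B_k\setminus\Sigma_k$. For $\rho\le\eta_ica_k$, Lemma \ref{l:compact} gives $\omega(y,\tilde\tau,A;\rho)\le s_i$, and so $\omega(y,\tau,A;\rho)\le3s_i$ by \eqref{e:omega1}. Now apply \eqref{e:large} with $s=s_i$ and with $\eta_ic$ in place of $c$. For large $k$, it extends the last bound to all $\rho\le\rho_*$, where $\rho_*$ is independent of $k$ and $y$. By \eqref{e:omega1} and \eqref{e:limit} we conclude that
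\[
\omega(y,\tau_i,A_i;\rho)\le7s_i\qquad\text{for all }\rho\le\rho_*.
\]
For $\rho_*\le\rho\le\rho_i$, the continuity of $\omega$ gives $\omega(y,\tau_i,A_i;\rho)\le\omega(x,\tau_i,A_i;\rho)+o(1)$ as $k\to\infty$, uniformly in $\rho$ and in $y\in B_k$. Therefore
\begin{equation}\label{e:good}
\Omega_i(y)\le\Omega_i(x)+o(1)\qquad\text{uniformly for }y\in B_k\setminus\Sigma_k.
\end{equation}

We next estimate the measure of $\Sigma_k$. By the $5r$-covering lemma there are pairwise disjoint balls $B^l\subset B(z_k,2a_k)$, of radii at most $ca_k$, such that the enlarged balls $5B^l$ cover $\Sigma_k$ and $\eta_i\nu(B^l)\le\int_{B^l}|H|^2\,d\nu$. The oscillation of $\varphi_k$ on $5B^l$ is at most $Cc$. Hence
\[
\int_{\Sigma_k}\varphi_k\,d\nu\le C\sum_l\nu(B^l)\Big(\inf_{B^l}\varphi_k+Cc\Big)\le\frac C{\eta_i}\int_{B(z_k,2a_k)}|H|^2(\varphi_k+Cc)\,d\nu.
\]
Since $|H|\le4m$, it follows from \eqref{e:doubling} that $\limsup_k\mathsf P_k(\Sigma_k)\le C(V+c)/\eta_i$. Combining this with \eqref{e:good} and letting $c\to0$, we obtain \eqref{e:penalty}.

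\step{4} We fix $c_0:=1/(4C_2)$, so that $C_2\sum_i\sigma_i/\eta_i\le1/2$ and $C_2\sum_i\sigma_i/s_i^2\le1/2$. By \eqref{e:competitors}, inequality \eqref{e:max} holds with $H=H(y)$ for $\nu$-almost every $y$. We integrate it with respect to $\mathsf P_k$ and let $k\to\infty$. The estimates \eqref{e:penalty} can be summed over $i$, because the $\Omega_i$ are uniformly bounded and $\sum_i\sigma_i<\infty$. Together with \eqref{e:mean} this gives
\[
(M^Tp+\beta)\cdot\theta+\tfrac12V\le(\Lambda+\tfrac12)|\theta|^2+\tfrac12V+\tfrac12|\theta|^2.
\]
Thus $(M^Tp+\beta)\cdot\theta\le(\Lambda+1)|\theta|^2$ for a dense set of $\theta$ in a neighbourhood of $0$. This implies \eqref{e:euler} and completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:targets}]
Under the hypothesis of (i) there is an isometric homogeneous homomorphism $\iota:\R^r\to\HH$. A Lipschitz map $f:\GG\to\R^r$ is differentiable at exactly the same points as $\iota\circ f$, so (i) follows from Theorem \ref{t:main}.

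For (ii), let $F:\GG\to\HH$ be Lipschitz and let $\pi_\HH$ be the horizontal projection of $\HH$. By Theorem \ref{t:uds}, the map $\pi_\HH\circ F$ is differentiable at some $x\in N$, with gradient $L$. As $\rho\to0$, the maps $y\mapsto\delta_{1/\rho}(F(x)^{-1}F(x\,\delta_\rho y))$ are precompact for locally uniform convergence. Each limit is a Lipschitz map $g$ with
\[
g(0)=0,\qquad\pi_\HH\circ g=L\pi.
\]
There is at most one such map, because a Lipschitz curve in $\HH$ is determined by its initial point and its horizontal projection. The maps $\delta_{1/\rho}\circ g\circ\delta_\rho$ and $y\mapsto g(z)^{-1}g(zy)$ have the same properties, so they coincide with $g$. Hence the limit is unique and is a homogeneous homomorphism, which means that $F$ is Pansu differentiable at $x$.
\end{proof}

\end{document}
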